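# Period maps with no Kato–Usui completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng and Robles proved that every two-parameter period map has a Kato–Usui completion after passing to a finite cover. We show that this fails in every dimension at least three. For even $n\ge2$ and $d\ge5$, the period map of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$ admits no compatible weak fan, on any compactification of any finite cover of the base. The same holds for suitable three-parameter subfamilies.

## 1. Introduction

### The problem

Let $\mathbb V$ be a polarized integral variation of Hodge structure on a smooth connected quasi-projective variety $B$. Write $V$ for its fibre at a base point, $D\subset\check D$ for the period domain and its compact dual, and $\mathfrak g$ for the Lie algebra of the isometry group of $V$.

A *nilpotent cone* is a pointed cone $\sigma\subset\mathfrak g_{\mathbb R}$ generated by finitely many commuting nilpotent elements $N_i\in\mathfrak g_{\mathbb Q}$. We write $\sigma^\circ$ for its relative interior. It is *horizontal at* $F\in\check D$ if $N_iF^p\subset F^{p-1}$ for all $i,p$. The pair $(\sigma,F)$ is a *nilpotent orbit* if moreover $\exp(\sum z_iN_i)F\in D$ for $\operatorname{Im}z_i\gg0$.

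A *weak fan* [KNU] is a set $\Sigma$ of nilpotent cones, closed under taking faces, such that:

> **(WF)** If $\sigma,\tau\in\Sigma$, $\sigma^\circ\cap\tau^\circ\ne\emptyset$, and $(\sigma,F)$ and $(\tau,F)$ are both nilpotent orbits for some $F\in\check D$, then $\sigma=\tau$.

Every fan is a weak fan.

**Definition.** A *Kato–Usui completion* of $\mathbb V$ consists of

- a smooth compactification $\overline B$ with simple normal crossing boundary and unipotent local monodromy, and
- a weak fan $\Sigma$ stable under the monodromy group,

with the following property. For the local nilpotent orbit $(\sigma_b,F_b)$ at any $b\in\overline B$, there is $\tau\in\Sigma$ such that $\sigma_b\subset\tau$ and $(\tau,F_b)$ is a nilpotent orbit.

These conditions are necessary for the period map to extend to a morphism from $\overline B$ to one of the logarithmic manifolds $\Gamma\backslash D_\Sigma$ of Kato, Nakayama and Usui [KU, KNU]; see also [DR, §1]. Those spaces were built to generalize toroidal compactifications to all period domains. The basic existence problem is whether every period map has such a completion, at least after a finite cover.

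### Previous results

Completions exist when $D$ is Hermitian [AMRT], when $B$ is a curve, and when the monodromy is abelian [KU].

Deng [D1] and Chen [Ch] completed two non-classical two-parameter examples of Hodge type $(1,2,2,1)$. Deng [D2] treated Calabi–Yau degenerations of types I and IV, using a restricted notion of weak fan.

The best general result is due to Deng and Robles [DR]: a completion exists whenever $\dim B=2$ and the monodromy is neat. They prove a finiteness theorem for intersections of cones in all dimensions, but leave existence open for $\dim B\ge3$. Deng and Tsimerman [DT] bypass the question. They glue local Kato–Usui extensions to compactify the Stein factorization of the period map, without a global weak fan.

On the negative side, Watanabe [Wa] and Deng [D1] showed that many period domains carry no *complete* fan, that is, no fan accommodating all nilpotent orbits at once. This does not obstruct a weak fan adapted to a given period map.

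### The result

Let $\mathbf P$ be the projective space of hypersurfaces of degree $d$ in $\mathbb P^{n+1}$. Let $\mathbf P^\circ$ be the locus of smooth ones, and let $\mathbb V$ be their primitive middle cohomology.

**Theorem 1.** *Let $n\ge2$ be even, $d\ge5$, and $3\le k\le\dim\mathbf P$. There is a smooth connected closed subvariety $B\subset\mathbf P^\circ$ of dimension $k$, with the same monodromy group as $\mathbf P^\circ$, which has the following property. For every dominant morphism $B'\to B$ from a smooth connected quasi-projective variety, the pull-back of $\mathbb V$ to $B'$ has no Kato–Usui completion.*

So the existence problem has a negative answer, and the theorem of Deng and Robles is optimal. The case $k=\dim\mathbf P$ is the universal family itself. It includes quintic surfaces and Calabi–Yau hypersurfaces of even dimension at least four. For surfaces the bound $d\ge5$ is sharp, since $d\le4$ is classical. We make no claim about odd $n$.

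### Method

We start from the reduction used by Chen [Ch, §4], following Deng [D1]. Two monodromy cones whose interiors meet have the same weight filtration. Intersections of conjugate cones therefore become an integral problem for a Levi factor. In Chen's example, integrality is used to exclude intersections. We use the same reduction to force them, with an indefinite orthogonal group as the Levi factor.

Section 3 shows that the forced intersections restrict every two-dimensional cone of a weak fan. The restriction is so strong that no three-dimensional monodromy cone of a certain shape can be covered near a ray of maximal norm.

Sections 4 and 5 realize the required cones by degenerating to a hypersurface with a singular point of type $Z_{11}$. The link between these singularities and K3 periods is classical [Br, Lo]. It was applied to surfaces of general type in [GPSZ].

## 2. Limits along arcs

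In this section $\mathbb V$ and $B$ are arbitrary. A *marking* is an identification of a fibre of $\mathbb V$ with $V$ by parallel transport. An *arc* is a holomorphic map from a small punctured disc to $B$ that is meromorphic at $0$. Its *centre* in a compactification is its limit point.

An arc with unipotent monodromy, together with a marking, gives a monodromy logarithm $N$ and a limit Hodge filtration $F$ [Sc]. We call $(N,F)$ a *limit* of $\mathbb V$. The set of limits is stable under the monodromy group. Ramifying an arc by $t\mapsto t^c$ multiplies $N$ by $c$.

Suppose $\overline B$ has normal crossing boundary and unipotent local monodromy. Consider an arc with centre $b$, along which the local equations of the boundary components through $b$ are $c_it^{a_i}+\cdots$ with $c_i\neq0$ and $a_i>0$. Its limit is
$$\Big(\sum a_iN_i,\ \exp\Big(\sum \tfrac{\log c_i}{2\pi\sqrt{-1}}N_i\Big)F_b\Big).\tag{2.1}$$

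We write $W(N)$ for the weight filtration of $N$, centred at $0$.

**Lemma 2.1.** *Let $(\overline B,\Sigma)$ be a Kato–Usui completion. There is a subset $\Sigma_0\subset\Sigma$, closed under faces and consisting of finitely many monodromy orbits, with the following property. For every limit $(N,F)$ there is $\tau\in\Sigma_0$ such that $N\in\tau^\circ$, $\tau$ is horizontal at $F$, and $W(N')=W(N)$ for all $N'\in\tau^\circ$.*

*Proof.* Let $Z$ be a connected stratum of $\overline B$. Choose a polydisc chart at a point of $Z$, and a marking. For $b\in Z$ in this chart, $\sigma_b=\sigma$ is constant and $F_b$ is holomorphic in $b$.

For each such $b$, take a cone of $\Sigma$ as in the Definition, and let $\tau_b$ be its smallest face containing $\sigma$. Then $\sigma^\circ\subset\tau_b^\circ$, and $\tau_b$ is horizontal at $F_b$. By [CK, Theorem 3.3], the weight filtration is constant on the relative interior of each face of a cone underlying a nilpotent orbit. So it is constant on $\tau_b^\circ$.

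There are countably many rational cones, and horizontality of a fixed cone at $F_b$ is a closed analytic condition on $b$. By Baire's theorem, one of the cones $\tau_b$, say $\tau_Z$, is horizontal at $F_b$ for all $b\in Z$ in the chart.

A change of chart changes $F_b$ by an element of $\exp(\sigma_{\mathbb C})$, which commutes with $\tau_Z$. By analytic continuation, $\tau_Z$ is horizontal at $F_b$ for every $b\in Z$ and a suitable marking.

Let $\Sigma_0$ consist of the faces of the monodromy conjugates of the finitely many $\tau_Z$. The claim follows from (2.1). ∎

**Lemma 2.2.** *Let $B'\to B$ be a dominant morphism of smooth connected quasi-projective varieties. If $(N,F)$ is a limit of $\mathbb V$, then $(cN,F)$ is a limit of its pull-back for some $c>0$.*

*Proof.* For a finite étale cover this is clear, because the universal covers agree and arcs lift after ramification.

Next, up to scaling $N$, every limit is attained by an arc inside any given dense Zariski-open subset. To see this, pass to a finite étale cover with neat monodromy and take a normal crossing compactification. By (2.1), a general perturbation of the arc by terms of high order does not change its limit.

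The image of $\pi_1(B')$ in $\pi_1(B)$ has finite index. Replacing $B$ by the corresponding cover, we may assume that $\pi_1(B')\to\pi_1(B)$ is onto. Choose the arc inside an open subset of the image of $B'$. It lifts after ramification, since convergent Puiseux series form an algebraically closed field. The marking lifts by surjectivity on $\pi_1$. ∎

## 3. The lattice obstruction

Root lattices are negative definite, $U$ denotes the hyperbolic plane, and $v^2=(v,v)$. Fix a root $r\in E_8$, so that $r^\perp=E_7$. Put
$$L=U\oplus E_7\ \subset\ L^+=U\oplus E_8\ \subset\ \Lambda=L^+\oplus U^{\oplus2},\qquad G=O(\Lambda).$$

Let $e,f$ be the isotropic basis of $U\subset L$, with $(e,f)=1$. Let $\mathcal P\subset L_{\mathbb R}$ be the closed positive cone containing $e$ and $f$. Linearly independent vectors of $\mathcal P$ have positive inner product.

We use the following fact [BHPV, Theorem I.2.9]. Since $\Lambda$ is even, unimodular and contains $U^{\oplus3}$, any two primitive embeddings in $\Lambda$ of an even lattice of rank at most two differ by an element of $G$.

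For $\eta\in E_7$ let $e_\eta=e+\frac12\eta-\frac18\eta^2f$. This is an isotropic vector of $\mathcal P$. Fix a set $R$ of representatives of $E_7/2E_7$ and a nonzero $\eta_0\in E_7$. Define finitely many *test cones*:
$$C_\eta=\operatorname{cone}(f,e_\eta)\quad(\eta\in R),\qquad C_*=\operatorname{cone}(e,f,e_{\eta_0}).$$
A *test vector* is a rational point in the relative interior of a test cone. Test vectors have positive square.

**Theorem 3.1.** *There is no set $\mathcal T$ of rational polyhedral cones in $\Lambda_{\mathbb R}$ with the following four properties.*

- **(a)** *$\mathcal T$ is closed under faces, and each member lies in $g\mathcal P$ for some $g\in G$.*
- **(b)** *There is a constant $K$ with $(w,w')\le K$ whenever $w,w'$ are primitive generators of rays, possibly equal, of one cone of $\mathcal T$.*
- **(c)** *If $\rho,\tau\in\mathcal T$ both lie in $gL^+_{\mathbb R}$ for some $g\in G$, and $\rho^\circ\cap\tau^\circ$ contains a vector of positive square, then $\rho=\tau$.*
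- **(d)** *For every $g\in G$ and every test vector $v$, there is $\tau\in\mathcal T$ with $gv\in\tau^\circ$ and $\tau\subset g\mathcal P$.*

No invariance of $\mathcal T$ is assumed. This is why the obstruction survives finite covers.

*Proof.* Suppose that $\mathcal T$ exists.

**Step 1.** *Let $\rho\in\mathcal T$ be two-dimensional. If $v,u\in\rho$ form a basis of $\Lambda\cap\operatorname{span}\rho$, then $(v-u)^2\ge0$.*

Suppose instead that $(v-u)^2\le-2$. By the four-square theorem, the sublattice $D_4\subset E_7$ represents every even integer $\le0$. Choose $\kappa\in D_4$ such that $\delta=r+\kappa$ satisfies $\delta^2=(v-u)^2$.

The vector $\delta$ is primitive in $E_8$. Indeed $(\delta,r)=-2$, so otherwise $\delta/2\in E_8$, and hence $\kappa/2\in D_4^*$. All vectors of $D_4^*$ have integral square. Then $(\delta/2)^2\in\frac12+\mathbb Z$, which is impossible.

Choose $r'\in E_8$ with $(r',r)=-1$. Then $\delta-2r'\in E_7$, so some $\eta\in R$ satisfies $\eta\equiv\delta\pmod{2E_8}$. Put
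$$v'=e+af+\tfrac12(\eta+\delta),\qquad u'=e+a'f+\tfrac12(\eta-\delta),$$
with $a,a'\in\mathbb Z$ chosen so that $v'^2=v^2$ and $u'^2=u^2$. These vectors lie in $L^+$, and
$$v'-u'=(a-a')f+\delta .$$
So $(v'-u')^2=(v-u)^2$, and the pairs $v',u'$ and $v,u$ have the same Gram matrix.

The lattice spanned by $v',u'$ is primitive, because $(v',f)=1$, $(v'-u',f)=0$, and $\delta$ is primitive. Hence some $g\in G$ sends $v'$ to $v$ and $u'$ to $u$.

Now $v'+u'=2e_\eta+tf$, where $4t=(v+u)^2>0$. So $v'+u'$ is a test vector. By (d) there is $\tau\in\mathcal T$ with $v+u\in\tau^\circ$ and $\tau\subset gL_{\mathbb R}$. Also $v+u\in\rho^\circ$ and $\rho\subset gL^+_{\mathbb R}$. By (c), $\rho=\tau$. This gives $v'-u'\in L$, contradicting $(\delta,r)\ne0$.

**Step 2.** *Let $\rho\in\mathcal T$ be two-dimensional, with $\rho\subset g\mathcal P$ and with primitive generators $v,w$ satisfying $w^2\le v^2$. Then $v$ is a sum of two linearly independent lattice vectors of $g\mathcal P\cap\operatorname{span}\rho$.*

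Complete $v$ to a basis $v,u$ of $\Lambda\cap\operatorname{span}\rho$. After changing the sign of $u$ and adding a multiple of $v$ to it, we may assume
$$w=bu-jv,\qquad 0\le j<b.$$
Then $u\in\rho$. By Step 1, either $u-v$ or $v-u$ lies in $g\mathcal P$.

In the first case, the expression $w=b(u-v)+(b-j)v$ gives $w^2>(b-j)^2v^2\ge v^2$, a contradiction. So $v-u\in g\mathcal P$, and $v=u+(v-u)$ is the required sum.

**Step 3: a ray of maximal norm.** By (b), we can choose a ray of $\mathcal T$ whose primitive generator $v$ has maximal square.

This square is positive. By (d), some cone of $\mathcal T$ contains a vector of positive square. Either that cone is a ray, or it has a two-dimensional face, and then Step 2 gives a ray generator of positive square.

Properties (a)–(d) are preserved when $\mathcal T$ is replaced by $g\mathcal T$. So we may assume
$$v=e+af,\qquad a\ge1.$$

We claim that *every $\tau\in\mathcal T$ with $v\in\tau\subset\mathcal P$ lies in $\operatorname{span}(e,f)$.*

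By (c), the face of $\tau$ containing $v$ in its relative interior is the ray $\mathbb R_{\ge0}v$. Let $\rho$ be a two-dimensional face of $\tau$ containing this ray. By maximality and Step 2, $v=u_1+u_2$, where $u_1,u_2\in\mathcal P$ are lattice vectors spanning the plane of $\rho$.

The integers $(u_i,f)$ are nonnegative, and their sum is $(v,f)=1$. So one $u_i$ is orthogonal to $f$, and is therefore a multiple of $f$. Thus $\operatorname{span}\rho=\operatorname{span}(e,f)$.

The span of a pointed polyhedral cone is generated by any one of its rays together with the two-dimensional faces through that ray. The claim follows.

**Step 4: the contradiction.** Since $v\in C_*$, there are test vectors $v_i\in C_*^\circ$ converging to $v$. By (d), $v_i\in\tau_i\subset\mathcal P$ for some $\tau_i\in\mathcal T$. We show that only finitely many distinct $\tau_i$ occur.

Write $v_i=\sum_j c_jw_j$, where $c_j\ge0$ and the $w_j$ are the primitive generators of $\tau_i$. Since $(w_j,v)\ge1$, we have $\sum c_j\le(v_i,v)$. For large $i$ we also have $2v_i-v\in\mathcal P$. By (b), each primitive generator $w$ of $\tau_i$ then satisfies
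$$(v,w)\le2(v_i,w)\le2K\,(v_i,v).$$
The right side is bounded. As $v^2>0$, only finitely many $w\in L\cap\mathcal P$ satisfy such a bound.

So a single closed cone $\tau$ equals $\tau_i$ for infinitely many $i$, and it contains $v$. By Step 3, $\tau\subset\operatorname{span}(e,f)$. But no point of $C_*^\circ$ lies in this plane. ∎

## 4. A hypersurface with a $Z_{11}$ point

From now on $n=2m\ge2$ and $d\ge5$. Let $h$ be the hyperplane class.

For a smooth hypersurface $X$, give $V=H^n_{\rm prim}(X,\mathbb Z)$ the cup product multiplied by $(-1)^{m+1}$, and twist it to weight $0$. The form is negative on the real classes of type $(0,0)$, and positive on the real classes of type $(1,-1)+(-1,1)$. The lattice $V$ is even, since it is generated by vanishing cycles, which have square $-2$.

We have
$$h^{1,-1}\ge4,\qquad h^{0,0}\ge44.\tag{4.1}$$
Indeed, before twisting, $h^{n-q,q}_{\rm prim}$ counts the elements of $\{1,\dots,d-1\}^{n+2}$ with sum $(q+1)d$. For $n=2$ the two numbers in (4.1) are $\binom{d-1}3$ and $(2d^3-6d^2+7d-3)/3$. Appending $(1,d-1)$ shows that they do not decrease with $n$.

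### 4.1. The singularity

In affine coordinates $x_1,\dots,x_{n-1},y,z$, let
$$\varphi=y^3z+z^5+x_1^2+\dots+x_{n-1}^2 .$$
This is Arnold's singularity $Z_{11}$. It has weight $30$ when $x_i,y,z$ have weights $15,8,6$. A basis of its Milnor algebra consists of $yz^4$, of weight $32$, and the ten monomials
$$\mu\in\{1,z,z^2,z^3,z^4,y,yz,yz^2,yz^3,y^2\}$$
of weight less than $30$. Every monomial of weight greater than $32$ lies in the Jacobian ideal.

For $s\in S=\mathbb C^{10}$ put $\varphi_s=\varphi+\sum s_\mu\mu$. Let $S^\circ$ be the locus where $\{\varphi_s=0\}$ is smooth. The group $\mathbb C^*$ acts on $S$ with positive weights, and the Milnor lattices form a $\mathbb C^*$-equivariant local system on $S^\circ$. With our sign convention this local system is independent of the even number $n$, by stabilization [AGV].

We use two classical results.

**(Z1)** [Ga, Br] The Milnor lattice is $M\cong U^{\oplus2}\oplus E_7$.

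**(Z2)** [Br, Lo] Take $n=2$. The periods of $\operatorname{Res}(dx_1\,dy\,dz/\varphi_s)$ define a monodromy-equivariant holomorphic map from the universal cover of $S^\circ$ to a component $D_M$ of
$$\{[\omega]\in\mathbb P(M_{\mathbb C}):\ \omega^2=0,\ (\omega,\bar\omega)>0\}.$$
The induced map $\operatorname{per}:S^\circ\to\mathcal A=O^+(M)\backslash D_M$ is a dominant morphism of varieties. Here $O^+(M)$ is the stabilizer of $D_M$.

Write $M=U_0\oplus L$, where $U_0$ is a hyperbolic plane with standard basis $e_0,f_0$. For $v$ orthogonal to $U_0$, in $M$ or in a larger quadratic space, put
$$N_v(x)=(x,e_0)v-(x,v)e_0 .$$
These operators are skew and satisfy
$$N_vf_0=v,\qquad N_vN_w(x)=-(v,w)(x,e_0)e_0.\tag{4.2}$$
In particular they commute and are nilpotent. After applying $-1$ on $L$ if necessary, we have
$$D_M=\{[\exp(N_\xi)f_0]:\ \xi\in L_{\mathbb C},\ \operatorname{Im}\xi\in\mathcal P^\circ\}.$$

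### 4.2. A linear system

Let $\mathfrak L$ be the vector space spanned by

- the polynomial $y\,\partial_z\varphi=y^4+5yz^4$, and
- the monomials of degree at most $d$ and weight greater than $32$ that are not powers of $z$.

Define an affine space $A=\varphi+\mathfrak L$ if $d=5$, and $A=\varphi+z^d+\mathfrak L$ if $d>5$. For $\psi\in A$, let $X_\psi\subset\mathbb P^{n+1}$ be the hypersurface obtained by homogenizing to degree $d$ with a variable $x_0$. Let $o$ be the origin, $\ell$ the closure of the $z$-axis, and $\Pi=\mathbb P^{n+1}\setminus\ell$.

**(i) At $o$, every $\psi\in A$ is right equivalent to $\varphi$.** A substitution $z\mapsto z-cy$ brings $\psi$ to the form $\varphi+(\text{terms of weight}>32)$. These terms lie in the Jacobian ideal and are removed by successive coordinate changes [AGV, vol. I, §12.6].

Moreover, $t^{-30}\psi(t\cdot x)\to\varphi$ as $t\to0$, for the weighted action. Hence near $o$ the set $X_\psi\setminus\{o\}$ is smooth and transverse to all small weighted spheres, locally uniformly in $\psi$.

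**(ii) Every $X_\psi$ is smooth along $\ell\setminus\{o\}$.** Its equation restricts on $\ell$ to $z^5$ if $d=5$, and to $z^5(x_0^{d-5}+z^{d-5})$ otherwise.

**(iii) The system $\mathfrak L$ has no base points on $\Pi$ and embeds it.** It contains $x_i^{d-1}$ times every homogeneous coordinate. The same holds for $y^{d-1}$, except that $x_0y^4$ is replaced by $x_0y^4+5yz^4$ when $d=5$. In all cases, dividing by $x_i^d$ or $y^d$ gives coordinates on the chart $x_i\neq0$ or $y\ne0$.

Let $A^\circ\subset A$ be the set where $o$ is the only singular point of $X_\psi$. By (i)–(iii) and Bertini's theorem it is open and dense, and the family is topologically locally trivial over it. Since $M$ is nondegenerate, $X_\psi$ is a rational homology manifold for $\psi\in A^\circ$. So
$$T_\psi=(h^m)^\perp\subset H^n(X_\psi,\mathbb Q)$$
is a pure polarized Hodge structure.

Let $X$ be a smooth hypersurface near $X_\psi$. The Milnor fibre gives an embedding $M\subset V$. Put $T=M^\perp\subset V$. Since $X_\psi$ is obtained from $X$ by collapsing the Milnor fibre, specialization gives an isometry
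$$T_\psi\cong T_{\mathbb Q}.\tag{4.3}$$
The lattice $M$ has signature $(2,9)$. By (4.1), $T$ has at least $6$ positive and $35$ negative directions.

**Lemma 4.1.** *For very general $\psi\in A$, the Hodge structure $T_\psi$ has no nonzero Hodge class.*

*Proof.* We first show that $T_\psi$ has no nonzero $\pi_1(A^\circ)$-invariant class. Let $\alpha$ be invariant. Let $\mathcal X\subset\mathbb P^{n+1}\times A$ be the total space. By (iii), its open subset $\mathcal X_\Pi=\mathcal X\cap(\Pi\times A)$ is an affine bundle over $\Pi$. As $\Pi$ is a vector bundle over $\mathbb P^{n-1}$, we get $H^n(\mathcal X_\Pi,\mathbb Q)=\mathbb Qh^m$.

Take a resolution of $\mathcal X$ that is an isomorphism over $\mathcal X_\Pi$. By the global invariant cycle theorem [De, 4.1.1], the pull-back of $\alpha$ to a general fibre extends to a smooth compactification of this resolution. Therefore $\alpha$ restricts to a multiple of $h^m$ on $X_\psi\cap\Pi$.

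Restriction to $X_\psi\cap\Pi$ is injective on $H^n$, since it removes finitely many points from a rational homology manifold of real dimension $2n$. Hence $\alpha\in\mathbb Qh^m\cap T_\psi=0$.

By (iii), $A\setminus A^\circ$ is the image of an affine bundle over $\Pi$, so it is irreducible. It is a hypersurface, because we have just seen that the monodromy is nontrivial. It is an open part of the dual variety of $\Pi$, embedded by the linear span of $A$. By biduality, its general member has exactly one singular point in $\Pi$, and that point is a node.

The monodromy on $T_\psi$ is thus generated by one conjugacy class of Picard–Lefschetz reflections. The vanishing cycles span $T_\psi$, as there are no invariants. A nonzero invariant subspace pairs nontrivially with some vanishing cycle, so it contains that cycle and hence all of them. So the monodromy representation is irreducible.

At a very general point, the Hodge classes form a monodromy-invariant subspace. This subspace is not all of $T_\psi$, because the form is definite on Hodge classes and $T$ is indefinite. So it is zero. ∎

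Fix a very general $\psi$ and put $X_0=X_\psi$. Take a nearby smooth $X$ as base point, and let $\Gamma\subset O(V)$ be the monodromy group of $\mathbf P^\circ$.

**Lemma 4.2.** *The inclusion $M=U_0\oplus L\subset V$ extends to an inclusion $U_0\oplus\Lambda\subset V$. Every isometry of $U_0\oplus\Lambda$, and every isometry of $M$, is the restriction of an element of $\Gamma$.*

*Proof.* We first show that $V\to M^*$ is onto. The lattice $M$ has squarefree discriminant, so it is primitive in the unimodular lattice $H^n(X,\mathbb Z)$. Hence $H^n(X,\mathbb Z)\to M^*$ is onto.

Now $X_0\cap\Pi$ is a general hyperplane section of the smooth $(n+1)$-fold $\Pi$. By the quasi-projective Lefschetz theorem [GM, II.1.2], the map
$$H_n(X_0\cap\Pi,\mathbb Z)\to H_n(\Pi,\mathbb Z)=H_n(\mathbb P^{n+1},\mathbb Z)$$
is onto. So there is a cycle of degree one on $X_0$ that avoids $o$. It gives a class $c\in H^n(X,\mathbb Z)$ orthogonal to $M$ with $c\cdot h^m=1$. Subtracting multiples of $c$ shows that $V\to M^*$ is onto.

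Next, $T$ is the orthogonal complement of a sublattice of rank $12$ in a unimodular lattice. So its discriminant group is generated by at most $12$ elements. By [Ni, Corollary 1.13.5], an even indefinite lattice splits off $U$ if its rank exceeds the minimal number of generators of its discriminant group by at least $3$. Applying this four times gives $T=U^{\oplus4}\oplus T'$.

Choose $p\in V$ whose image in $M^*$ is not in $M$. After subtracting an element of $M$, this image is a vector $\omega\in E_7^*$ with $\omega^2=-3/2$. After adding an element of $U^{\oplus4}$, we may assume that $p$ is orthogonal to the last three copies of $U$ and that $p^2=-2$.

Then $(p-\omega)^2=-1/2$. So $E_7+\mathbb Zp$ is even, negative definite and unimodular of rank $8$. It is therefore $E_8$, and $r=2(p-\omega)$ is a root with $r^\perp=E_7$. This $E_8$ is orthogonal to the two hyperbolic planes in $M$ and to three of those in $T$. We obtain
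$$U_0\oplus\Lambda\oplus U'\subset V,\qquad U'\cong U.$$

By Beauville's theorem [Be], for $n$ even and $d\ge4$ the monodromy group consists of the isometries of $H^n(X,\mathbb Z)$ that fix $h^m$ and have trivial real spinor norm. Extend a given isometry of $U_0\oplus\Lambda$ by the identity on its orthogonal complement. The element $-1_{U'}$ has nontrivial spinor norm. Composing with it if necessary gives an element of $\Gamma$.

Finally, an isometry of $M$ acts trivially on $M^*/M=\mathbb Z/2$. It therefore extends to $U_0\oplus\Lambda$. ∎

## 5. Realizing the test cones

Let $\Omega$ be a small ball around $[X_0]$ in $\mathbf P$. Over $\Omega^\circ=\Omega\cap\mathbf P^\circ$, the Milnor lattices form a local subsystem $\mathbb M\subset\mathbb V$. The monodromy of $\Omega^\circ$ is trivial on $\mathbb M^\perp$, by (4.3).

Let $v\in L_{\mathbb Q}\cap\mathcal P^\circ$. We say that an arc in $\mathbf P^\circ$ with centre $[X_0]$ has *type $v$* if some positive power of its monodromy on $\mathbb M$ equals $\exp(cN_v)$ with $c>0$, under some isometry of a fibre of $\mathbb M$ with $M$. This depends only on the free homotopy class in $\Omega^\circ$ of a small loop on the arc.

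**Lemma 5.1.** *For each test cone $C$ there are an irreducible analytic germ $(Y,0)$ of dimension at most $3$ and a holomorphic map $\chi:(Y,0)\to(\mathbf P,[X_0])$ with the following property. Every rational $v\in C^\circ$ is the type of an arc $\chi\circ\beta$, where $\beta:(\mathbb C,0)\to(Y,0)$ is holomorphic.*

*Proof.* Let $v_1,\dots,v_l\in L$ generate $C$, where $l=\dim C\le3$. By (Z2), there is a dense Zariski-open set $\mathcal A'\subset\mathcal A$, contained in $\operatorname{per}(S^\circ)$, over which all stabilizers in $O^+(M)$ equal $\{\pm1\}$.

For $\xi_0\in L_{\mathbb C}$ with $\operatorname{Im}\xi_0\in\mathcal P^\circ$, define a map from the punctured polydisc:
$$\nu:(\Delta^*)^l\to\mathcal A,\qquad \nu(q)=[\exp(N_\xi)f_0],\qquad \xi=\xi_0+\sum_i\frac{\log q_i}{2\pi\sqrt{-1}}\,v_i .$$
This is well defined because $\exp(N_{v_i})\in O^+(M)$. It extends holomorphically to a map from $\Delta^l$ to the Baily–Borel compactification [Bo]. Choose $\xi_0$ so that the image of $\nu$ meets $\mathcal A'$.

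Then $\nu$ is a point of $\mathcal A'$ over the field of meromorphic germs at $0\in\mathbb C^l$. It lifts to a point $s$ of $S^\circ$ over a finite extension. This extension is the field of meromorphic functions on a normal germ $(Y,0)$, finite over $(\mathbb C^l,0)$.

The weights on $S$ are positive and $\operatorname{per}$ is $\mathbb C^*$-invariant. After rescaling $s$ by a suitable nonzero holomorphic germ, we may therefore assume that $s:Y\to S$ is holomorphic and $s(0)=0$. There is a hypersurface germ in $(\mathbb C^l,0)$ off whose preimage $s$ takes values in $S^\circ$ and $\operatorname{per}\circ s=\nu$ takes values in $\mathcal A'$.

Up to scaling, $v=\sum a_iv_i$ with positive integers $a_i$. For general constants $c_i$, the curve $q_i=c_it^{a_i}$ is not contained in that hypersurface. After ramification it lifts to a curve $\beta$ in $Y$.

For a suitable identification of the Milnor lattice with $M$, the period map along $s\circ\beta$ lifts to
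$$\zeta\mapsto[\exp(N_{\xi_1+c\zeta v})f_0],\qquad t=e^{2\pi\sqrt{-1}\,\zeta},$$
for some $\xi_1$ and some $c>0$. Since the stabilizers are $\{\pm1\}$, the monodromy is $\pm\exp(cN_v)$.

It remains to map $S$ to $\mathbf P$. Monomials of degree at least $6$ have weight greater than $32$. So the Jacobian ideal of $\varphi$ contains the sixth power of the maximal ideal, and by (i) so does that of $\psi$. As $d\ge5$, the universal hypersurface is a versal deformation of $(X_0,o)$.

The deformation $\varphi_s$ is therefore induced by a germ $j:(S,0)\to(\mathbf P,[X_0])$. Since $X_0$ is smooth away from $o$, the map $j$ sends $S^\circ$ into $\mathbf P^\circ$ near $0$. The pull-back $j^*\mathbb M$ is the local system of Milnor lattices on $S^\circ$. Put $\chi=j\circ s$. ∎

**Proposition 5.2.** *For $3\le k\le\dim\mathbf P$, there is a smooth connected closed subvariety $B\subset\mathbf P^\circ$ of dimension $k$ such that $\pi_1(B)\to\pi_1(\mathbf P^\circ)$ is onto and every test vector is the type of an arc in $B$.*

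*Proof.* Choose a smooth projective modification $\pi:\overline{\mathbf P}\to\mathbf P$ that is an isomorphism over $\mathbf P^\circ$ and has simple normal crossing boundary $\bigcup_{i\in I}Z_i$. We may assume that $\pi^{-1}([X_0])$ is a union of boundary components. An arc $\alpha$ in $\mathbf P^\circ$ has a *contact vector* $(\operatorname{ord}_{Z_i}\alpha)_i\in\mathbb Z^I$.

*The contact vectors of the arcs in Lemma 5.1 lie in finitely many rational subspaces of $\mathbb R^I$, each of dimension at most $3$.* To see this, take for each germ $Y$ a resolution $Y'\to Y$ on which $\chi$ lifts to $\overline{\mathbf P}$ and the boundary pulls back to a normal crossing divisor. Our arcs lift to $Y'$ after ramification. The compact fibre over $0$ is covered by finitely many charts in which each $Z_i$ pulls back to a monomial divisor. In each chart, the contact vector is an integral linear function of the orders of at most three coordinates.

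Choose finitely many integral linear forms on $\mathbb R^I$ so that each of these subspaces is cut out by some of them. Each form corresponds to an integral combination of the $Z_i$. By blowing up boundary strata, we can make the positive and negative parts of the pull-back of each combination disjoint. This is principalization of monomial ideals [Go].

These blow-ups subdivide the cone complex of the boundary. Each new cone embeds in $\mathbb R^I$, and each of our forms is either $\ge0$ or $\le0$ on it. A form that vanishes at a relative interior point of a new cone therefore vanishes on the whole cone.

The centre of an arc lies in the stratum whose cone contains its contact vector in its relative interior. So after these blow-ups, each of our arcs has its centre in a stratum of codimension at most $3$. This stratum lies over $[X_0]$.

Let $\overline B$ be a general complete intersection of very ample divisors, of dimension $k$, in the blown-up variety. Put $B=\overline B\cap\mathbf P^\circ$. By Bertini's theorem and [GM, II.1.2], $B$ is smooth and connected, and $\pi_1(B)\to\pi_1(\mathbf P^\circ)$ is onto. Also $\overline B$ meets every connected stratum of codimension at most $3$, and does so transversally.

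Let $\alpha$ be one of our arcs, with centre in the connected stratum $Z$. By transversality there is an arc $\alpha'$ in $B$, centred on $\overline B\cap Z$, with the same contact orders along the boundary components through $Z$. The loops of $\alpha$ and $\alpha'$ are freely homotopic in the complement of the boundary in any neighbourhood of $Z$. They are therefore freely homotopic in $\Omega^\circ$, and $\alpha'$ has the same type as $\alpha$. ∎

## 6. Proof of Theorem 1

Take $B$ from Proposition 5.2, with base point in $\Omega^\circ$. Its monodromy group is $\Gamma$.

For $v\in(U_0^\perp)_{\mathbb R}$ with $v^2\ne0$, formula (4.2) shows that $W(N_v)$ is the fixed filtration
$$W_{-2}=W_{-1}=\langle e_0\rangle,\qquad W_0=W_1=e_0^\perp,\qquad W_2=V.$$
We identify $\operatorname{Gr}^W_0$ with $U_0^\perp$. The elements of $\mathfrak g_{\mathbb R}$ that lower $W$ by two are exactly the $N_u$ with $u\in(U_0^\perp)_{\mathbb R}$. Indeed, such an element is determined by its value $u$ on $f_0$, by skewness.

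**Lemma 6.1.** *For every $g\in G$ and every test vector $v$, the variation $\mathbb V|_B$ has a limit $(cN_{gv},F)$, with $c>0$, for which all Hodge classes of $\operatorname{Gr}^W_0$ lie in $gL_{\mathbb Q}$.*

*Proof.* Take an arc of type $v$ in $B$. By Lemma 4.2, the isometry with $M$ in the definition of type is the restriction of a marking. After ramification, the monodromy logarithm is $cN_v$ on $M$ and zero on $T$. So it is $cN_v$ on $V$. Let $F$ be the limit filtration.

The specialization map from $H^n(X_0,\mathbb Q)$ to the limit is a morphism of mixed Hodge structures [PS, Ch. 11]. By (4.3) and Lemma 4.1, the summand $T_{\mathbb Q}$ of
$$\operatorname{Gr}^W_0V_{\mathbb Q}=L_{\mathbb Q}\oplus T_{\mathbb Q}$$
is a Hodge substructure with no nonzero Hodge class. Its orthogonal complement $L_{\mathbb Q}$ is also a Hodge substructure. Hence all Hodge classes lie in $L_{\mathbb Q}$.

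This proves the case $g=1$. In general, apply an element of $\Gamma$ that restricts to $1\oplus g$ on $U_0\oplus\Lambda$, as given by Lemma 4.2. ∎

Suppose that $B'\to B$ is dominant and that the pull-back of $\mathbb V$ has a Kato–Usui completion, with weak fan $\Sigma$. Let $\Sigma_0\subset\Sigma$ be given by Lemma 2.1. For a cone $\tau$ write $N_\tau=\{N_u:u\in\tau\}$. Define
$$\mathcal T=\{\tau\subset\Lambda_{\mathbb R}:\ N_\tau\in\Sigma_0,\ \text{and }\tau\subset g\mathcal P\text{ for some }g\in G\}.$$
We check the four properties of Theorem 3.1.

**(a)** This holds by construction.

**(b)** Let $w,w'$ be primitive generators of rays of $\tau\in\mathcal T$. Since $N_wf_0=w$, the operators $N_w,N_{w'}$ are primitive generators, in the lattice $\operatorname{End}(V)$, of rays of $N_\tau$. By (4.2), the nonnegative integer $(w,w')$ is the greatest common divisor of the matrix entries of $N_wN_{w'}$. This number is invariant under conjugation by $O(V)$. As $\Sigma_0$ consists of finitely many orbits, it is bounded.

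**(c)** Let $\rho,\tau\subset gL^+_{\mathbb R}$ be as in (c). We construct a filtration that forms a nilpotent orbit with both cones.

The space $V_1=(U_0\oplus gL^+)_{\mathbb R}$ has signature $(2,10)$. Give its complexification the filtration
$$F_1^1=\mathbb Cf_0,\qquad F_1^0=f_0^\perp,\qquad F_1^{-1}=V_{1,\mathbb C}.$$
Every $N_u$ with $u\in gL^+_{\mathbb R}$ is horizontal at $F_1$. For $\xi\in gL^+_{\mathbb C}$, the vector $\omega=\exp(N_\xi)f_0$ satisfies
$$\omega^2=0,\qquad(\omega,\bar\omega)=2(\operatorname{Im}\xi)^2.$$
So $\exp(N_\xi)F_1$ is a polarized Hodge structure with Hodge numbers $(1,10,1)$ whenever $(\operatorname{Im}\xi)^2>0$.

By (4.1) and a count of signatures, $V_1^\perp$ carries a polarized real Hodge structure $F_2$ with the remaining Hodge numbers of $V$. The operators $N_\xi$ vanish on $V_1^\perp$.

Each of $\rho,\tau$ lies in a translate of $\mathcal P$ and contains a vector of positive square. So all their relative interior points have positive square. Hence, with $F=F_1\oplus F_2$, both $(N_\rho,F)$ and $(N_\tau,F)$ are nilpotent orbits. By (WF), $\rho=\tau$.

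(If one takes $D$ to be a single connected component, choose $F_2$ accordingly. Reflection in a positive vector of $V_1^\perp$ exchanges the two components.)

**(d)** Let $g\in G$ and let $v$ be a test vector. By Lemmas 6.1 and 2.2, the pull-back to $B'$ has a limit $(cN_{gv},F)$ whose Hodge classes in $\operatorname{Gr}_0^W$ lie in $gL_{\mathbb Q}$. Lemma 2.1 gives a cone of $\Sigma_0$ that contains $N_{gv}$ in its relative interior, is horizontal at $F$, and has weight filtration $W$ throughout its relative interior.

All elements of this cone lower $W$ by two. So it equals $N_\tau$ for a rational cone $\tau\subset(U_0^\perp)_{\mathbb R}$.

The line $\operatorname{Gr}^W_2$ is spanned by $f_0$ and has type $(1,1)$. By horizontality, each rational $u=N_uf_0$ in $\tau$ is a Hodge class of $\operatorname{Gr}^W_0$. Thus $\tau\subset gL_{\mathbb R}$.

For $u\in\tau^\circ$ we have $W(N_u)=W$. So $N_u^2\ne0$, and hence $u^2\ne0$. Since $\tau^\circ$ is connected and contains $gv$, we get $\tau\subset g\mathcal P$. So $\tau\in\mathcal T$, and (d) holds.

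The set $\mathcal T$ thus satisfies (a)–(d), contradicting Theorem 3.1. This proves Theorem 1. ∎
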